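\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathcal Z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bR}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title[Higher order eigenvalues and bubbling]{Maximization of higher order eigenvalues: eventually only bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every conformal class on a closed surface, only finitely many of the conformal eigenvalues are attained by a metric. Beyond a threshold, each of them is obtained from the previous one by adding a round bubble. We also prove that $\lambda_k(g)A_g(M)\le 8\pi k+C(2-\chi(M))$ for all surfaces, all metrics and all $k$, with a universal constant $C$. The coefficient $8\pi$ and the linear dependence on the topology are optimal.
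\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $(M,g)$ is a closed connected Riemannian surface, orientable or not, with area $A_g(M)$ and Laplace eigenvalues
$$0=\lambda_0(g)<\lambda_1(g)\le\lambda_2(g)\le\dots$$
We are interested in the conformal eigenvalues
$$\Lambda_k=\Lambda_k(M,[g])=\sup_{\tilde g\in[g]}\lambda_k(\tilde g)A_{\tilde g}(M),$$
which are finite by a theorem of Korevaar \cite{Kor}. Nadirashvili and Sire \cite{NS} described the limit of a suitable maximizing sequence as a measure $\mu_r+\mu_s$. Here $\mu_r$ is a regular part, given by a harmonic map to a sphere, and $\mu_s$ is a sum of at most $k-1$ Dirac masses, the bubbles. Their theorem does not say how the area is shared between the two parts. We answer this question for all large $k$.

One more invariant is needed. A \emph{conformal disc} centred at $x$ is a conformal coordinate $z$ mapping a neighborhood of $x$ onto the unit disc $\D$, with $z(x)=0$. For an open set $U\subset M$, let $h_U(x)$ be the infimum of the ratio $|dz|^2/g$ at $x$ over all such discs contained in $U$. Then $h_Mg$ is the Hahn pseudometric \cite{Hahn}, and its area
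$$\mathcal A=\int_Mh_M\,dA_g$$
depends only on $[g]$. It vanishes on the sphere.

\begin{theorem}\label{main}
Let $(M,g)$ be a closed connected Riemannian surface.

{\rm(i)} There is an integer $k_0=k_0(M,[g])$ such that, for every $k>k_0$,
$$\Lambda_k=\Lambda_{k_0}+8\pi(k-k_0),$$
and no metric in $[g]$ attains $\Lambda_k$, even if finitely many conical singularities are allowed. If $\chi(M)<0$ and $s$ is the systole of the hyperbolic metric in $[g]$, one can take $k_0\le C|\chi(M)|(1+1/s)$.

{\rm(ii)} For every $k\ge1$,
$$8\pi k\le\Lambda_k\le 8\pi k+\min\big\{8\mathcal A,\ C(2-\chi(M))\big\}.$$

In both statements $C$ is a universal constant.
\end{theorem}

In the language of \cite{NS}, the regular part eventually stops changing. Let $k_*$ be the last index at which $\Lambda_k>\Lambda_{k-1}+8\pi$. It exists by (i) and \cite{Pe1}, except on the sphere, where we put $k_*=1$. Let $\mu_*g$ be a maximal metric of area one for $\Lambda_{k_*}$. For every $k\ge k_*$, the gluing construction of \cite{CE} then gives a maximizing sequence with limit
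$$\frac{\Lambda_{k_*}}{\Lambda_k}\,\mu_*+\frac{8\pi}{\Lambda_k}\sum_{i=1}^{k-k_*}\delta_{x_i}.$$

The theorem of \cite{NS} was refined by Petrides \cite{Pe2} and by Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP2} into an alternative: either $\Lambda_k=\Lambda_{k-1}+8\pi$, or $\Lambda_k$ is attained. To our knowledge, this alternative had been decided for all large $k$ only on the sphere \cite{KNPP1} and on the projective plane \cite{Kar}. Both proofs use the twistor description of harmonic spheres, which is not available in higher genus. A threshold is necessary in (i), since $\Lambda_2$ is attained in some conformal classes of genus two \cite{KNPP2}. For $k=2$ on tori, see the recent results of Pigazzini \cite{Pig} and Kang \cite{Kang}.

Part (ii) should be compared with the following bounds in genus $\gamma$. Hassannezhad \cite{Has} obtained $\Lambda_k\le C(k+\gamma)$, and \cite{KNPP2} gives $\Lambda_k\le8\pi k[(\gamma+3)/2]$. Caniato's inequality \cite[Theorem 1.4]{Ca} gives $\Lambda_k\le16\pi k+8\pi(\gamma-1)$. On a torus of modulus $a+ib$, Kang \cite{Kang} proved $\Lambda_k\le8\pi k+2\pi^2\lceil k/2\rceil/b$. For $\gamma\geq1$, all these bounds exceed $8\pi k$ by a quantity proportional to $k$. The remainder in (ii) is independent of $k$. Its order in $\gamma$ cannot be improved, because the supremum of $\Lambda_1$ over conformal classes grows linearly with $\gamma$ (see \cite{CE}). On a flat torus, $\mathcal A\le4A_g(M)/\mathrm{sys}(g)^2$. In the equilateral class we therefore get, for all $k\ge1$,
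$$20.4<\frac{8\pi^2}{\sqrt3}-8\pi\le\Lambda_k-8\pi k\le16\sqrt3<27.8 .$$
Kao, Lai and Osting \cite{KLO} conjecture that the second inequality is an equality. We do not prove this. Nor do we decide whether $k_0$ can be bounded in terms of the topology alone.

As in \cite{NS}, we work with Schr\"odinger operators. For a bounded function $W$, let $N(W)$ be the index of the form $\int_M|\nabla f|^2-Wf^2$. We use the following known facts.

\begin{itemize}
\item[(F1)] $\Lambda_k\ge\Lambda_{k-1}+8\pi$ for $k\ge1$, where $\Lambda_0=0$ \cite[Theorem B]{CE}. On the sphere, $\Lambda_k=8\pi k$ \cite{KNPP1}.
\item[(F2)] If $\Lambda_k>\Lambda_{k-1}+8\pi$, then $\Lambda_k$ is attained by a metric which is smooth outside finitely many conical points \cite{Pe2,KNPP2}. Every such maximal metric is proportional to $Vg$, where $V=|\nabla\Phi|^2$ for a smooth harmonic map $\Phi:M\to\mathbb S^m$ whose components are $\lambda_k$-eigenfunctions \cite{EI,Kok,Pe2}. Thus
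$$\int_MV=\Lambda_k,\qquad N(V)\le k.$$
We call such a $\Phi$ a \emph{maximal map}.
\item[(F3)] If $W$ is bounded, of any sign, and $N(W)\le k$, then $\int_MW\le\Lambda_k$; see \cite{GNS} and \cite[Theorem 2.7]{KNPP2}.
\end{itemize}

Section \ref{reg} bounds the energy of any harmonic map by its index, with a remainder term. It uses the loop of flat connections \cite{Poh,Uhl} and its Fourier filtration \cite{Seg}, together with the computation behind the Bergman--Schiffer form of the Grunsky inequalities \cite{BS}. Section \ref{sing} shows that a small remainder forces the map to split into round bubbles, and that two of them create an extra negative eigenvalue. The idea of gaining from the interaction of many bubbles goes back to Bahri and Coron \cite{BC}. Section \ref{end} combines the two estimates.

\section{Proof of Theorem \ref{main}: the energy of the regular part}\label{reg}

In this section $\Phi:M\to\mathbb S^m$ is any nonconstant harmonic map, $V=|\nabla\Phi|^2$, and
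$$Q(f)=\int_M|\nabla f|^2-Vf^2 .$$
In a conformal coordinate, densities such as $V$ and $h_U$ are taken with respect to Lebesgue measure. A dot denotes the complex bilinear extension of a scalar product, and $\|\cdot\|$ is the $L^2$ norm.

\subsection{Step 1: A flat bundle}

Put $B=d\Phi\,\Phi^T-\Phi\,d\Phi^T$ and $D=d-B$. The connection $D$ satisfies $D\Phi=0$ and preserves $\Phi^\perp$, while $B$ exchanges $\mathbb R\Phi$ and $\Phi^\perp$. The harmonic map equation reads $D_{\bar z}B_z=0$. It implies that the connections
$$D+\zeta B_z\,dz+\zeta^{-1}B_{\bar z}\,d\bar z,\qquad|\zeta|=1,$$
are flat, and they are clearly orthogonal. We let them act on Fourier series in $\zeta$.

More precisely, consider square summable sequences $X=(X^j)_{j\in\mathbb Z}$, with $X^j\in\C\Phi$ for even $j$ and $X^j\in\Phi^\perp\otimes\C$ for odd $j$. Those with $X^{-j}=\overline{X^j}$ form a real Hilbert bundle $H$. The formulas
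\begin{equation}\label{conn}
(X_z)^j=D_zX^j+B_zX^{j-1},\qquad (X_{\bar z})^j=D_{\bar z}X^j+B_{\bar z}X^{j+1}
\end{equation}
define a flat metric connection on $H$, which we denote by $d$. A change of orientation is compensated by $j\mapsto-j$, so $H$ is also defined when $M$ is not orientable. On a conformal disc we trivialize $H$ by parallel transport.

Let $\Psi$ be the section with $\Psi^0=\Phi$ and all other components zero. Then
$$|\Psi|=1,\qquad|d\Psi|^2=V,\qquad\Psi_{z\bar z}=-\tfrac14V\Psi .$$
Both $\Psi_z$ and $\Psi_{zz}$ have only components with $j\ge1$. Hence
\begin{equation}\label{iso}
\Psi_z\cdot\Psi_z=\Psi_{zz}\cdot\Psi_{zz}=\Psi_{zz}\cdot\Psi=0 .
\end{equation}
In particular, on a disc, $\Psi$ is a \emph{conformal} harmonic map into the unit sphere of a Hilbert space.

Write $\pi_{\ge j}$ for the projection onto the components of index at least $j$. An $H$-valued one-form can be written $\omega=\alpha\,dz+\bar\alpha\,d\bar z$, with $|\omega|^2=4|\alpha|^2$. Let $P$ be the orthogonal projection which replaces $\alpha$ by $\pi_{\ge1}\alpha$.

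\begin{lemma}\label{key}
For every Lipschitz section $X$ of $H$,
$$Q(X\cdot\Psi)=\|dX\|^2-2\|P\,dX\|^2 .$$
\end{lemma}

\begin{proof}
Passing to a double cover, we may assume that $M$ is oriented. Let $f=X\cdot\Psi$ and $Y=\pi_{\ge0}X$. By \eqref{conn}, we have the orthogonal decompositions
$$Y_z=f_z\Psi+\pi_{\ge1}X_z,\qquad Y_{\bar z}=f\Psi_{\bar z}+\pi_{\ge0}X_{\bar z}.$$
Since the connection is flat and metric, Stokes' formula gives $\|Y_z\|=\|Y_{\bar z}\|$. As $X$ is real, we obtain
$$\tfrac14Q(f)=\|\pi_{\ge0}X_{\bar z}\|^2-\|\pi_{\ge1}X_z\|^2=\|X_{\bar z}\|^2-2\|\pi_{\ge1}X_z\|^2 .\qedhere$$
\end{proof}

\subsection{Step 2: A pointwise inequality}

For an open set $U\subset M$, let $N_U$ be the index of $Q$ on $C_c^\infty(U)$. Let $\Pi_U$ be the orthogonal projection of $L^2$ onto the closure $\mathcal D_U$ of $\{dX:X\in C_c^\infty(U;H)\}$.

Suppose that $\omega=\alpha\,dz+\bar\alpha\,d\bar z$ is smooth and compactly supported in a conformal disc. Then
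\begin{equation}\label{grunsky}
2\|\Pi_\D\omega\|^2-\|\omega\|^2=-\frac4\pi\Re\iint\left(\frac{\alpha(x)\cdot\alpha(y)}{(\bar x-\bar y)^2}+\frac{\alpha(x)\cdot\overline{\alpha(y)}}{(1-\bar xy)^2}\right),
\end{equation}
where the first term is a principal value. Indeed, let $G=\frac1{2\pi}\log\frac{|1-x\bar y|}{|x-y|}$. We have
$$\|\Pi_\D\omega\|^2=\iint G(x,y)\operatorname{div}\omega(x)\cdot\operatorname{div}\omega(y),\qquad\operatorname{div}\omega=2(\alpha_{\bar z}+\bar\alpha_z),$$
and it remains to integrate by parts using
$$G_{\bar x\bar y}=-\frac1{4\pi(\bar x-\bar y)^2},\qquad G_{\bar xy}=\frac14\delta(x-y)-\frac1{4\pi(1-\bar xy)^2}.$$
The same computation applies to the projection onto exact forms on the Riemann sphere. It gives \eqref{grunsky} without the second term in the integral.

\begin{pro}\label{point}
For every open set $U$ there are finite families of functions $\bu=(u_j)$ and of $H$-valued one-forms $\bR=(R_j)$ on $U$, such that each form $u_j\,d\Psi+R_j$ is closed, and
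\begin{align}
&\int_U|\bu|^2V+\int_U|\bR|^2\le N_U,\label{trace}\\
&\int_U(\mathbf v\cdot\bu)^2V\le|\mathbf v|^2\quad\text{for every constant vector }\mathbf v,\label{bessel}\\
&V\le8\pi|\bu|^2V+8h_U\quad\text{a.e. in }U.\label{pw}
\end{align}
\end{pro}

\begin{proof}
Let $P_1$ be the pointwise projection onto the line $\mathbb R\,d\Psi$, so that $P_1\le P$. By Lemma \ref{key} and density, the form $2\|P_1\omega\|^2-\|\omega\|^2$ cannot be positive definite on a subspace of $\mathcal D_U$ of dimension greater than $N_U$. Hence the spectrum of $\Pi_UP_1\Pi_U$ above $1/2$ consists of at most $N_U$ eigenvalues $t_j\le1$, with orthonormal eigenvectors $\omega_j\in\mathcal D_U$. Define $u_j$ and $R_j$ by
$$P_1\omega_j=u_j\,d\Psi,\qquad R_j=\omega_j-P_1\omega_j.$$
Orthonormality gives \eqref{trace} and \eqref{bessel}.

The operator $P_1\Pi_UP_1$ has the same spectrum above $1/2$, with unit eigenvectors $t_j^{-1/2}P_1\omega_j$. Let $\omega=\phi\,d\Psi$, where $\phi$ is real and supported in a conformal disc $\D\subset U$. Since $2t_j-1\le t_j$, we get
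\begin{equation}\label{upper}
2\|\Pi_\D\omega\|^2-\|\omega\|^2\le2\|\Pi_U\omega\|^2-\|\omega\|^2\le\Big|\int\phi\,\bu V\Big|^2 .
\end{equation}
By \eqref{iso} and Taylor's formula,
$$\Psi_z(x)\cdot\Psi_z(y)=-\tfrac12\big(\Psi_z(x)-\Psi_z(y)\big)^2=-\tfrac1{32}V(x)^2(\bar x-\bar y)^2+O(|x-y|^3).$$
Centre the disc at a Lebesgue point of $\bu V$, and let $\phi$ run through an approximation of the Dirac mass at the centre. Then \eqref{grunsky} and \eqref{upper} give, at that point,
$$\frac{V^2}{8\pi}-\frac V\pi\le|\bu|^2V^2 .$$
Taking the infimum over all discs with this centre proves \eqref{pw}.
\end{proof}

For $U=M$, integrating \eqref{pw} yields
\begin{equation}\label{global}
\int_MV+8\pi\int_M|\bR|^2\le8\pi N(V)+8\mathcal A .
\end{equation}
On the sphere this says that $\int V\le8\pi N(V)$. That inequality was previously obtained by twistor methods, from the work of Ejiri \cite{Ej}; see \cite{KNPP1,Kar}.

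\section{Proof of Theorem \ref{main}: the bubbles}\label{sing}

For maximal maps, the remainder $\bR$ controls the energy locally.

\begin{pro}\label{local}
There is a universal constant $C$ with the following property. Let $\Phi$ be a maximal map, let $U$ be open, and let $\bR$ be given by Proposition \ref{point}. Then, for every conformal disc $\D\subset U$,
$$\int_{\frac12\D}V\le C\Big(1+\int_\D|\bR|^2\Big).$$
\end{pro}

The proof occupies this section. Maximality enters only through the next lemma.

\begin{lemma}\label{remove}
Let $\Phi$ be a maximal map and let $\eta:M\to[0,1]$ be smooth. Let $F\subset H^1(M)$ be a subspace on which $Q$ is negative definite, and whose elements solve $\Delta f+Vf=0$ near the support of $\eta$. Then
$$8\pi\dim F\le\int_M(1-\eta^2)V+|\nabla\eta|^2 .$$
\end{lemma}

\begin{proof}
Put $W=\eta^2V+\eta\Delta\eta$. For every $v$,
\begin{equation}\label{cut}
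Q(\eta v)=\int\eta^2|\nabla v|^2-Wv^2\le\int|\nabla v|^2-Wv^2 .
\end{equation}
Also $Q(f,\eta v)=0$ for $f\in F$. Hence $N(W)\le k-\dim F$. By (F3) and (F1),
$$\int\eta^2V-|\nabla\eta|^2=\int W\le\Lambda_k-8\pi\dim F=\int V-8\pi\dim F.\qedhere$$
\end{proof}

From now on we suppose that Proposition \ref{local} is false. We then have a sequence of maximal maps and conformal discs, on varying surfaces, with
\begin{equation}\label{contra}
\Big(1+\int_\D|\bR_n|^2\Big)^{-1}\int_{\frac12\D}V_n\to\infty .
\end{equation}
We pass to subsequences freely and often omit the index $n$. We shall find a three-dimensional space $F$ and a cutoff $\eta$ which violate Lemma \ref{remove}.

\subsection{Step 1: Choice of an annulus}

For $A=\{r^-\le|z-x|\le r^+\}$ and $L\ge1$, write $LA=\{r^-/L\le|z-x|\le Lr^+\}$.

\begin{lemma}\label{annulus}
There are annuli $A_n$, centred in $\frac34\D$ and with radii $0<r^-<r^+\to0$, such that $\int_{A_n}V_n\ge17\pi$ and, for every $L$,
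$$\limsup_n\int_{LA_n}V_n<\infty,\qquad\int_{LA_n}|\bR_n|^2+h_{U_n}\to0 .$$
\end{lemma}

\begin{proof}
We use \cite[Theorem 1.1]{GNY}: for a finite nonatomic measure $\nu$ on the plane and any integer $m$, there are $m$ annuli or discs $A$ with $\nu(A)\ge c_L\nu(\C)/m$ whose enlargements $LA$ are disjoint. That theorem is stated for $L=2$ in doubling metric spaces, and we apply it to the distance $|x-y|^{\log2/\log L}$.

Take for $\nu$ the energy measure restricted to $\frac12\D$, and let $m$ be the integer part of $c_L\nu(\C)/18\pi$. By disjointness, at most $C_L$ of the annuli have outer radius greater than $L^{-2}$. By \eqref{contra}, one of the others satisfies $\int_{LA}|\bR_n|^2\to0$. Now let $L=L_n$ tend to infinity slowly. We obtain annuli $A_n'$ of energy at least $18\pi$, such that the diameter of $L_nA_n'$ and $\int_{L_nA'_n}|\bR_n|^2$ tend to zero. Translate their centres to the origin. There are two cases.

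Suppose first that, for some $\tau>0$, all discs $D(y,\tau|y|)$ with $y\in\sqrt{L_n}A_n'$ have energy less than $18\pi$. Then any concentric subannulus $A_n\subset A_n'$ of energy $17\pi$, with $r^->0$, has bounded energy in each $LA_n$.

Otherwise there are $y_n\in\sqrt{L_n}A_n'$ and $\tau_n\to0$ such that $D(y_n,\tau_n|y_n|)$ has energy at least $18\pi$. Put $D_n=D(y_n,|y_n|/2)$, and let $r(y)$ be the least radius for which $D(y,r)\cap D_n$ has energy $18\pi$. Let $y$ maximize $\operatorname{dist}(y,\partial D_n)/r(y)$ in $D_n$. The maximum tends to infinity, and $r(\cdot)\ge r(y)/2$ on $D(y,Lr(y))$ for large $n$. So this last disc has energy at most $CL^2$. We take for $A_n$ the disc $D(y,r(y))$ with a tiny concentric disc removed.

Finally, $h_{U_n}$ is bounded on $\frac34\D$, and $LA_n$ shrinks to a point.
\end{proof}

\subsection{Step 2: Passing to the limit}

Centre $A_n$ at the origin. We identify a point $p=(x,r)$ of the hyperbolic space $\mathbb H^3$ with the round metric
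$$g_p=\frac{4r^2|dz|^2}{(r^2+|z-x|^2)^2}$$
on the Riemann sphere, and put $|p|=(|x|^2+r^2)^{1/2}$. The hyperbolic distance $\rho$ satisfies
\begin{equation}\label{dist}
e^{\rho(p,p')}\asymp\frac{r^2+r'^2+|x-x'|^2}{rr'} .
\end{equation}
The \emph{direction of $p'$ seen from $p$} is the endpoint of the geodesic ray from $p$ through $p'$. A \emph{scale} is a sequence $p=(x_n,r_n)$ such that $r^-/L\le|p|\le Lr^+$ for some $L$. Examples are the two ends $o^\pm=(0,r^\pm)$.

Given a scale, the maps $\Psi_n(x_n+r_nz)$ have locally bounded energy in $\C$ minus at most one point. The small energy regularity theorem holds with constants independent of the target dimension, since it follows from $\Delta V\ge-2V^2$ and linear elliptic estimates. So the functions $\Psi_n(x)\cdot\Psi_n(y)$, after rescaling, subconverge smoothly outside a closed countable set $\Sigma$, which has at most two accumulation points in the sphere. The limit defines a conformal harmonic map into a Hilbert sphere. This is the sense in which we speak of convergence of $\Psi_n$.

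We recall the monotonicity formula for such a map $\Psi$. Let $a$ be the image of an immersed point and $f=1-a\cdot\Psi$. Let $a^\perp$ be the component of $a$ orthogonal to $\Psi$ and to the tangent plane. In the induced metric, whose area element is $V/2$, we have $\Delta f=2(1-f)$ and $|\nabla f|^2=2f-f^2-|a^\perp|^2$. Therefore
\begin{equation}\label{mono}
\Delta\log(f+\tau)=-1+\frac{2\tau+\tau^2+|a^\perp|^2}{(f+\tau)^2}\qquad(\tau>0).
\end{equation}
As $\tau\to0$, the term $2\tau/(f+\tau)^2$ concentrates a mass $4\pi$ at the chosen point.

\begin{lemma}\label{round}
Every nonconstant limit is a conformal diffeomorphism onto an equatorial two-sphere.
\end{lemma}

\begin{proof}
We work in the rescaled coordinate $z=z_1+iz_2$. Let $\Omega$ be a smooth connected domain whose closure avoids $\Sigma$ and the isolated branch points of the limit. For a one-form $\beta\in H_0^1(\Omega)$, set
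$$Y=2V^{-1}(\beta_1\partial_1\Psi+\beta_2\partial_2\Psi).$$
By conformality, $Y\cdot d\Psi=\beta$. Testing the closed form $u_j\,d\Psi+R_j$ against $dY$ gives
$$\Big|\int_\Omega u_j\,d\beta\Big|\le C\|\beta\|_{H^1}\|R_j\|_{L^2(\Omega)} .$$
Every $L^2$ function of mean zero on $\Omega$ is the density of some $d\beta$, with $\|\beta\|_{H^1}$ controlled by its $L^2$ norm. Summing over $j$, we find constant vectors $\mathbf c_n$ with
$$\|\bu_n-\mathbf c_n\|_{L^2(\Omega)}\le C\|\bR_n\|_{L^2(\Omega)}\to0.$$
Now \eqref{pw} gives $\liminf|\mathbf c_n|^2\ge1/8\pi$. Also, \eqref{bessel} with $\mathbf v=\mathbf c_n/|\mathbf c_n|$ gives $|\mathbf c_n|^2\int_\Omega V_n\le1+o(1)$. Since $\Omega$ is arbitrary, the limit has energy at most $8\pi$, that is, area at most $4\pi$.

The set $\Sigma$ has zero capacity, so the left side of \eqref{mono} has integral zero. Letting $\tau\to0$ shows that the area is at least $4\pi+\int|a^\perp|^2/f^2$. Hence $a^\perp\equiv0$ for every choice of $a$, and the image lies in an equatorial two-sphere. The map is then holomorphic or antiholomorphic of finite area. It extends across $\Sigma$ and has degree one.
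\end{proof}

\subsection{Step 3: Bubbles and necks}

After moving a scale $a$ with nonconstant limit by a bounded distance, we may assume that the limit is an isometry for $g_a$. We then call $a$ a \emph{bubble}. A \emph{compact part} of $a$ is a fixed compact subset of $\C\setminus\Sigma$, in the rescaled coordinate.

Bubbles at diverging mutual distance have disjoint compact parts for large $n$. A bubble with $r^-/L\le|a|\le Lr^+$ carries a definite amount of energy in $10LA_n$, so there are only finitely many of them for each $L$. We extract bubbles as long as possible for $L=1,2,\dots$, and take a diagonal subsequence. This gives a countable family $\Z$ of bubbles at diverging mutual distances, such that any scale with a nonconstant limit, along any subsequence, stays at bounded distance from one of them.

We may assume that each of the countably many ratios and differences considered below has a finite or infinite limit. Let $\Z_L$ be the finite set of bubbles $a$ which either stay at bounded distance from $o^+$ or $o^-$, or satisfy $\lim|a|/r^+\le L$ and $\lim r^-/|a|\le L$.

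\begin{lemma}\label{neck}
{\rm(a)} For every $L$, the energy in $LA_n$ outside sufficiently large compact parts of the bubbles of $\Z_{4L}$ is arbitrarily small for large $n$.

{\rm(b)} Let $p,q\in\Z_1$ be distinct, and suppose that no other bubble stays at bounded distance from the geodesic $[p,q]$. Take the circle of $g_p$-radius $\tau$ around the direction of $q$ seen from $p$, and the analogous circle with $p$ and $q$ exchanged. The oscillation of $\Psi_n$ on their union tends to zero as $n\to\infty$ and then $\tau\to0$.
\end{lemma}

\begin{proof}
This is the usual bubble tree statement \cite{Par}. We give the argument because the target is not fixed. Put
$$\sigma(y)=\min\Big\{|y|,\ \min_{a\in\Z_{4L}}\big(|y-x_a|+r_a\big)\Big\}.$$
The function $\sigma^2V$ is bounded on $2LA_n$. Otherwise a point selection as in Lemma \ref{annulus} would give a nonconstant limit at a scale $(y,r)$ with $r/\sigma(y)\to0$, and such a scale diverges from all of $\Z$. By the same property of $\Z$, we have $\sigma^2V(y_n)\to0$ whenever $y_n\in LA_n$ and the scale $(y_n,\sigma(y_n))$ diverges from all bubbles.

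Now split $LA_n$ along the tree spanned in $\mathbb H^3$ by $\Z_{4L}$ and $o^\pm$. Each vertex gives a \emph{body}, which is a connected set of bounded diameter for the metric $|dy|/\sigma$. Each edge gives a \emph{neck}, which is a round annulus of diverging modulus on which $\sigma$ is comparable to the distance to the centre. The body of a bubble lies in a compact part. On the other bodies, the energy and the oscillation of $\Psi_n$ tend to zero. Given $\tau>0$, we can enlarge the bodies so that, for large $n$, all concentric circles in the necks have images of length at most $\tau$.

Consider a subannulus $\Omega$ of a neck with energy at most $5\tau$. Testing \eqref{mono} against $(t-f)_+$, with $t\le2$, shows that $\{f<t\}\cap\Omega$ has induced area at least $\pi t$ if it avoids $\partial\Omega$. So every point of $\Psi(\Omega)$ lies within $C\sqrt\tau$ of $\Psi(\partial\Omega)$. By connectedness, $\Psi(\Omega)$ has diameter at most $C\sqrt\tau$. For small $\tau$ and $a\in\Psi(\Omega)$, it follows that
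$$\frac12\int_\Omega V\le\int_\Omega V\,a\cdot\Psi\le\int_{\partial\Omega}|\partial_\nu\Psi|\le2\tau ,$$
where the last step uses conformality. Thus no subannulus has energy exactly $5\tau$. Each neck therefore has energy at most $4\tau$ and oscillation at most $C\sqrt\tau$. Both statements follow.
\end{proof}

\subsection{Step 4: Choice of two bubbles}

The energy of $A_n$ exceeds $16\pi$ by a fixed amount, and compact parts of bubbles outside $\Z_1$ eventually miss $A_n$. By Lemma \ref{neck}(a), $\Z_1$ has at least three elements.

Put $\rho_a=\min_\pm\rho(a,o^\pm)$. Call a pair of distinct bubbles $a,a'\in\Z_1$ \emph{admissible} if $\rho(a,a')\le\rho_a+\rho_{a'}+O(1)$. Admissible pairs exist, since two of any three bubbles have the same nearest end. Let $p,q$ be an admissible pair at minimal distance, and set
$$\ell=\rho(p,q),\qquad\eps=e^{-\ell}\to0 .$$
For any other bubble $a$,
\begin{equation}\label{alt}
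\text{either }\ a\in\Z_1\text{ and }\rho(p,a)\ge\ell,\qquad\text{or }\ \rho(p,a)-\rho_p\to\infty ,
\end{equation}
and the same holds with $q$ in place of $p$. For $a\in\Z_1$, this follows by asking whether the pair $p,a$ is admissible. If $a\notin\Z_1$ and $\lim|a|/r^+>1$, then $r_a/r^+\to0$, and \eqref{dist} gives $\rho(p,a)-\rho(p,o^+)\to\infty$. The inner end is treated by inversion.

Since $\rho(p,a)$ and $\rho(q,a)$ diverge, \eqref{alt} and admissibility imply
$$\rho(p,a)+\rho(q,a)-\ell\to\infty.$$
Thus $a$ diverges from the geodesic $[p,q]$, and Lemma \ref{neck}(b) applies. Moreover, the directions of $p$ and $q$ seen from $a$ are asymptotically the same for $g_a$.

We now enclose everything except $p$ and $q$ in discs of the Riemann sphere, called \emph{holes}. Let $L$ be large. Below, $C$ may depend on the sequence, but not on $L$ or $n$. The first two holes are
$$D^+=\{|z|>Lr^+\},\qquad D^-=\{|z|<r^-/L\}.$$
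For each $a\in\Z_{4L^2}\setminus\{p,q\}$, the hole $D_a$ is the complement of the closed disc of $g_a$-radius $\tau_a^2$ around the direction of $p$ seen from $a$. The numbers $\tau_a$ are fixed independently of $L$ and $n$, with $\sum_{a\in\Z}|\log\tau_a|^{-1/2}$ small. The radii of the holes in the metric $g_p$ satisfy
\begin{equation}\label{radii}
\operatorname{rad}_pD^\pm\le CL^{-1}e^{-\rho_p},\qquad\operatorname{rad}_pD_a\le C_ae^{-\rho(p,a)},
\end{equation}
and likewise for $q$.

Choose smooth logarithmic cutoffs supported in the holes. The cutoff $\eta_+$ equals $1$ for $|z|\ge L^2r^+$, and $\eta_-$ equals $1$ for $|z|\le r^-/L^2$. The cutoff $\eta_a$ equals $1$ outside the disc of $g_a$-radius $\tau_a$ around the same direction as above. Let $1-\eta$ be the product of all the functions $1-\eta_\pm$ and $1-\eta_a$, and extend $\eta$ by $1$ to the surface. By Lemma \ref{neck}(a), the energy of $\{\eta<1\}$ is at most $16\pi+2\pi\sum\tau_a^2+o(1)$. Hence, for $L$ large and then $n$ large,
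\begin{equation}\label{cheap}
\int(1-\eta^2)V+|\nabla\eta|^2\le17\pi .
\end{equation}

\subsection*{Proof of Proposition \ref{local}}

Consider Lipschitz maps $X$ from the Riemann sphere to the fibre of $H$ which are constant on each hole. Let $\mathcal D$ be the $L^2$ closure of their differentials. We normalize $X=0$ on $D^+$ and regard $X$ as a section on the surface. The function $X\cdot\Psi$ then solves $\Delta f+Vf=0$ near the support of $\eta$.

For forms $\omega$ supported in $\D$ with $P\omega=\omega$, put
$$\mathcal K(\omega)=2\|\Pi_{\mathcal D}\omega\|^2-\|\omega\|^2 .$$
Suppose that $\mathcal K(\omega)>0$, and let $\omega'=\Pi_{\mathcal D}\omega$. Then $\|\omega'\|^2=\langle\omega',\omega\rangle\le\|P\omega'\|\|\omega\|$, so $2\|P\omega'\|^2>\|\omega'\|^2$. By Lemma \ref{key} and density, it therefore suffices to show that $\mathcal K$ is positive definite on a three-dimensional space. Indeed, Lemma \ref{remove} will then contradict \eqref{cheap}.

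We identify $\omega=\alpha\,dz+\bar\alpha\,d\bar z$ with $\alpha\,dz$. Let $\Pi$ be the projection onto all exact forms on the sphere. The spherical version of \eqref{grunsky} gives
$$\mathcal K(\alpha)=\Re K(\alpha,\alpha)-2E(\alpha),$$
where
$$K(\alpha,\alpha')=-\frac4\pi\iint\frac{\alpha(x)\cdot\alpha'(y)}{(\bar x-\bar y)^2},\qquad E(\alpha)=\operatorname{dist}(\Pi\omega,\mathcal D)^2 .$$
The complex bilinear form $K$ is M\"obius invariant, and $E$ is a nonnegative real quadratic form.

\medskip
\emph{The form $K$.} Change the coordinate $z$ by a M\"obius map, so that $p=(0,1)$ and $q=(0,1/\eps)$. In the coordinate $w=1/(\eps z)$ we then have $q=(0,1)$. Up to an isometry of the target, the limit at $p$ is
$$\Psi=\frac{(2\Re z,\,2\operatorname{Im}z,\,|z|^2-1)}{1+|z|^2},\qquad\Psi_z=\frac{(1-\bar z^2,\,-i(1+\bar z^2),\,2\bar z)}{(1+|z|^2)^2}.$$
Set $m_j(\phi)=\int\phi\,\bar z^j(1+|z|^2)^{-2}$. For this limit, a direct computation gives
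$$K(\phi\Psi_z,\tilde\phi\Psi_z)=\frac8\pi m_0(\phi)m_0(\tilde\phi).$$
Fix smooth complex functions $\phi_0,\phi_1$, supported in a small disc on which the convergence is smooth, such that
$$m_0(\phi_0)=1,\qquad m_0(\phi_1)=m_2(\phi_1)=0,\qquad m_1(\phi_1)=\tfrac12 .$$
For the limit map, $\int\phi_1\Psi_z=(0,0,1)=\Psi(\infty)$.

Put $\alpha_j=\phi_j\,\partial_z\Psi_n\,dz$. Define $\phi_j'$ and $\alpha_j'$ in the same way at $q$, using $w$. All these forms lie in the range of $P$. By \eqref{iso}, the integrands of $K(\alpha_i,\alpha_j)$ are uniformly bounded, so we can pass to the limit. After adding $o(1)\phi_0$ to $\phi_1$ and $o(1)\phi_0'$ to $\phi_1'$, we have
$$K(\alpha_0,\alpha_0)\to\tfrac8\pi,\qquad K(\alpha_0',\alpha_0')\to\tfrac8\pi,\qquad K(\alpha_0,\alpha_1)=K(\alpha_0',\alpha_1')=0 .$$
For $y=1/(\eps w)$ we have $(x-y)^{-2}dx\,dy=-\eps(1-\eps xw)^{-2}dx\,dw$. Hence
$$K(\alpha_i,\alpha_j')=\frac{4\eps}\pi\Big(\int\phi_i\,\partial_z\Psi_n\Big)\cdot\Big(\int\phi_j'\,\partial_w\Psi_n\Big)+O(\eps^2)=O(\eps).$$
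When $i=j=1$, Lemma \ref{neck}(b) shows that the two integrals are asymptotically the same real unit vector. Thus
\begin{equation}\label{inter}
K(\alpha_1,\alpha_1')=\big(\tfrac4\pi+o(1)\big)\eps .
\end{equation}

\medskip
\emph{The form $E$.} Put $\kappa_p=\eps^2+L^{-2}e^{-2\rho_p}$, and define $\kappa_q$ similarly. We claim that, for large $n$ and every $\theta\in\C$ with $|\theta|=1$,
\begin{equation}\label{err}
E(\theta\alpha_j)\le C\kappa_p,\qquad E(\theta\alpha_j')\le C\kappa_q .
\end{equation}

We first observe the following. Given $c$ discs of small total radius $s$ on a round sphere, there is a $3$-Lipschitz map which is constant on each disc and is the identity outside a set of area $C_cs^2$. To construct it, replace two discs by one containing both whenever their doubles meet. When the doubles are disjoint, collapse each disc radially inside its double.

Apply this in the metric $g_p$ to $D^\pm$ and to the holes $D_a$ with $a\in\Z_1$. Their number is independent of $L$. By \eqref{alt} and \eqref{radii}, their total radius is at most $C\sqrt{\kappa_p}$. Then apply it to discs containing the images of the remaining holes. Their number depends on $L$, but their total radius is $o(e^{-\rho_p})$. The composition $\Xi$ is $9$-Lipschitz and constant on every hole. For large $n$, it is the identity outside a set of $g_p$-area at most $C\kappa_p$.

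For the form $\omega$ associated with $\theta\alpha_j$, we have $\Pi\omega=dX$ with $X$ a Newtonian potential which is $C$-Lipschitz for $g_p$. Since $d(X\circ\Xi)\in\mathcal D$,
$$E(\theta\alpha_j)\le\|dX-d(X\circ\Xi)\|^2\le C\kappa_p.$$
The same argument applies at $q$, and \eqref{err} follows.

\medskip
\emph{The third direction.} Admissibility gives $e^{-\rho_p-\rho_q}\le C\eps$. Therefore
$$\delta:=\frac{\sqrt{\kappa_p\kappa_q}}\eps\le C\Big(\eps+\frac1L\Big).$$
Let $t^4=\kappa_q/\kappa_p$ and
$$\alpha_*=\theta\,\eps^{-1/2}\big(t\alpha_1\pm t^{-1}\alpha_1'\big),\qquad|\theta|=1 .$$
By \eqref{inter}, one of the two signs gives $|K(\alpha_*,\alpha_*)|\ge2$, whatever the values of $K(\alpha_1,\alpha_1)$ and $K(\alpha_1',\alpha_1')$. We choose $\theta$ so that $K(\alpha_*,\alpha_*)$ is real and positive. From \eqref{err} and $\kappa_p,\kappa_q\ge\eps^2$, we get
$$E(\alpha_*)\le C\delta,\qquad|K(\alpha_*,\alpha_0)|^2+|K(\alpha_*,\alpha_0')|^2\le C\eps(t^2+t^{-2})\le C\delta .$$
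So the matrix of $\mathcal K$ on the real span of $\alpha_0,\alpha_0',\alpha_*$ differs by $O(L^{-1/2})+o(1)$ from a diagonal matrix with entries at least $2$. It is positive definite for $L$ large and then $n$ large. This is the required contradiction. \qed

\section{Proof of Theorem \ref{main}: conclusion}\label{end}

By (F1), the sequence $\Lambda_k-8\pi k$ is nondecreasing and vanishes at $k=0$. By (F2), it increases only at indices for which a maximal map exists. It is therefore enough to bound $k$ and $\int V-8\pi k$ for maximal maps. Inequality \eqref{global} already gives $\Lambda_k\le8\pi k+8\mathcal A$. On the sphere this proves (ii).

Put $\Gamma=3-\chi(M)$. From now on, all constants are universal. The class $[g]$ contains a metric $g_0$ with two properties.
\begin{itemize}
\item Every point is the centre of a conformal disc of diameter at most $1$, on which $C^{-1}|dz|^2\le g_0\le C|dz|^2$.
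\item There are at most $C\Gamma$ disjoint flat cylinders $(0,T)\times\mathbb S^1$, with $T\in4\mathbb N$, whose complement has area at most $C\Gamma$.
\end{itemize}
If $\chi(M)>0$, take the round metric. If $\chi(M)=0$, take a flat metric of systole $2\pi$. If $\chi(M)<0$, start from the hyperbolic metric and use the collar lemma. On the collar of each short geodesic, replace the metric by the conformal flat one of circumference $2\pi$, interpolating near the boundary, where the two are comparable. A flat M\"obius band becomes a cylinder once a bounded neighborhood of its core is removed. For $\chi(M)<0$, the area of $g_0$ is at most $C|\chi(M)|(1+1/s)$. We write $|\cdot|$ for area with respect to $g_0$.

Let $\Phi$ be a maximal map, let $U$ be open, and let $U'\subset U$ be at distance at least $2$ from $M\setminus U$. Then $h_U\le C$ on $U'$, and Proposition \ref{point} gives
\begin{equation}\label{one}
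\int_{U'}V+8\pi\int_U|\bR|^2\le8\pi N_U+C|U'| .
\end{equation}
We can cover $U'$ by at most $C(|U'|+\Gamma)$ discs $\frac12\D$ such that the discs $\D$ lie in $U$ and have bounded overlap. Proposition \ref{local} then gives
\begin{equation}\label{two}
\int_{U'}V\le C\Big(|U'|+\Gamma+\int_U|\bR|^2\Big).
\end{equation}

\subsection*{Proof of (i)}
Take $U=U'=M$. Since $\int V\ge8\pi k$ and $N_M\le k$, inequality \eqref{one} gives $\int|\bR|^2\le C|M|$. Hence, by \eqref{two},
$$8\pi k\le\int_MV\le C(|M|+\Gamma).$$
This bounds the indices $k$ for which a maximal map exists, and (i) follows from (F1) and (F2).

\subsection*{Proof of (ii)}
Divide each cylinder into segments of length $4$. Call a segment \emph{light} if its energy is at most $E_0$, a large universal constant fixed below. In each cylinder containing a light segment, consider the first and the last one. Let $Z$ be the open cylinder between their middle circles, which is empty if they coincide. Let $Z'$ be the union of these light segments and everything between them. Put
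$$U=M\setminus\bigcup\overline Z,\qquad U'=M\setminus\bigcup Z' .$$

The set $U'$ contains no light segment, so
$$|U'|\le C\Gamma+\frac{8\pi}{E_0}\int_{U'}V.$$
Eliminating $\int|\bR|^2$ between \eqref{one} and \eqref{two}, we find a universal $c>0$ with
$$(1+c)\int_{U'}V\le8\pi N_U+C\Gamma+\frac C{E_0}\int_{U'}V .$$
We fix $E_0=C/c$ and obtain
\begin{equation}\label{thick}
\int_{U'}V\le8\pi N_U+C\Gamma .
\end{equation}

Each nonempty $Z$ embeds conformally in the sphere, and we compare with the sphere by a cutoff, as Kang does for tori \cite{Kang}. Choose $\eta\in C_c^\infty(Z)$ with $0\le\eta\le1$ and $\int|\nabla\eta|^2\le C$, equal to $1$ between the two light segments. By \eqref{cut}, the potential $\eta^2V+\eta\Delta\eta$, transplanted to the sphere, has index at most $N_Z$. By (F3) and (F1), its integral is at most $8\pi N_Z$. Therefore
\begin{equation}\label{thin}
\int_{Z'}V\le8\pi N_Z+2E_0+C .
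\end{equation}
This also holds when $Z$ is empty.

The open sets $U$ and $Z$ are disjoint, so $N_U+\sum N_Z\le k$. Adding \eqref{thick} and the at most $C\Gamma$ inequalities \eqref{thin} gives
$$\Lambda_k=\int_MV\le8\pi k+C\Gamma .$$
If $M$ is not the sphere, then $\Gamma\le2(2-\chi(M))$. The proof of Theorem \ref{main} is complete. \qed

\end{document}
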